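\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\vr}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Weyl numbers and the West decomposition problem]
{Rate of decay of Weyl numbers and the West decomposition problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable complex Banach space $X$ and an operator $T \in B(X)$, with $T^2$ compact, such that $T+K$ has infinitely many non-zero eigenvalues for every compact $K$. Thus a Riesz operator need not be the sum of a compact and a quasinilpotent operator, which solves the West decomposition problem in the negative. The obstruction comes from $s$-numbers: every compact operator on $X$ has Weyl numbers $o(n^{-1/3})$, while those of $T$ are of order $n^{-1/3}$.
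\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with two related questions about a Banach space $X$. How slowly can the $s$-numbers of a compact operator on $X$ decay? How far can the eigenvalues of a given operator be moved by a compact perturbation?

The {\it approximation numbers} and the {\it Weyl numbers} of $T \in B(X,Y)$ are
$$
\begin{array}{lll}
a_n(T) & = & \inf \{ \|T-S\| : S \in B(X,Y), \, \rank S < n \} , \\
x_n(T) & = & \sup \{ a_n(Tu) : u : \ell_2 \to X, \, \|u\| \leq 1 \} .
\end{array}
$$
Both scales are additive: for instance, $x_{m+n-1}(S+T) \leq x_m(S) + x_n(T)$. An operator $T$ on a complex Banach space is a {\it Riesz operator} if it is quasinilpotent modulo the compact operators. This is the case if some power of $T$ is compact. We list the non-zero eigenvalues $\lambda_n(T)$ of a Riesz operator by non-increasing modulus and with algebraic multiplicity, adding zeros if there are only finitely many. Pietsch's form of Weyl's inequality \cite[Section 3.6]{Pie} states that
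\begin{equation}
|\lambda_{2n-1}(T)| \leq e \big( x_1(T) \cdots x_n(T) \big)^{1/n} .
\label{eq:weyl}
\end{equation}

Our starting point is a lethargy theorem of Oikhberg \cite{Oi}. Given infinite dimensional spaces $X$, $Y$ and a sequence $\alpha_n \searrow 0$, he constructed a compact $T : X \to Y$ with $\alpha_n/9 \leq a_n(T) \leq 3\alpha_{\lceil n/6 \rceil}$ and $x_n(T) \geq \alpha_n/(9\sqrt n)$. He also showed that the factor $\sqrt n$ is needed for the pair $(c_0,\ell_1)$. For operators with prescribed eigenvalues, see \cite{KRe}.

One can also try to prescribe the eigenvalues of $T+K$, where $T$ is a given Riesz operator and $K$ is compact. The basic case is that of the zero sequence. In 1966, West \cite{We} proved that every Riesz operator on a Hilbert space is the sum of a compact and a quasinilpotent operator. The {\it West decomposition problem} asks whether the same holds on every Banach space (see \cite{BMSW}). The answer is positive when the eigenvalues decay fast enough (Laurie and Radjavi \cite{LR}), on $c_0$ and on $\ell_p$, $1 \leq p < \infty$ (Davidson and Herrero \cite{DH}), and on spaces of non-trivial type (Zhong \cite{Zh}). To the best of our knowledge, the general case has remained open. We settle it.

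\begin{theorem}\label{thm:west}
There exist a separable complex Banach space $X$ and an operator $T \in B(X)$ such that $T^2$ is approximable and
$$
\sum_{n=1}^\infty |\lambda_n(T+K)|^3 = \infty
$$
for every compact $K \in B(X)$. In particular, the Riesz operator $T$ is not the sum of a compact and a quasinilpotent operator.
\end{theorem}

Two other Hilbert space theorems fail for this operator. Stampfli \cite{St} showed that the spectrum of any operator can be reduced to its Weyl spectrum by a compact perturbation. Olsen \cite{Ol} showed that a polynomially compact operator is a compact perturbation of an algebraic one. Our $T$ is polynomially compact and has Weyl spectrum $\{0\}$, but the spectrum of $T+K$ is always infinite.

The space comes from the following result, which says that lethargy for Weyl numbers can fail on the whole algebra of compact operators.

\begin{theorem}\label{thm:decay}
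Suppose $2 \leq q < \infty$, and $E$ is a separable rearrangement invariant space of real functions on $[0,1]$, of cotype $q$. Then $E$ is isometric to a subspace of a separable Banach space $X$ such that, for every compact $K \in B(X)$,
$$
\sup_n n^{1/q} x_n(K) \leq C \|K\|
\quad \text{and} \quad
\lim_n n^{1/q} x_n(K) = 0 .
$$
The constant $C$ depends only on $E$.
\end{theorem}

Taking $q=2$, we see that the factor $\sqrt n$ in the theorem of \cite{Oi} cannot be improved by any choice of a compact operator, even when $X=Y$.

The closest earlier work is Pisier's \cite{PiG}. He constructed a space $P$ on which every {\it approximable} operator is nuclear, and John \cite{Jo} proved that every compact operator from $P$ to $P^*$ is nuclear. Since $P$ fails the Approximation Property, these results do not control the compact operators from $P$ to itself, and Theorem~\ref{thm:west} requires exactly such control. Like Pisier, we build $X$ by repeated push-outs, a technique going back to Kislyakov \cite{Ki}. We perform them along random subspaces of rapidly increasing dimension. A vector valued form of Kashin's theorem \cite{Ka} (Lemma~\ref{l:kashin}) then shows that different steps of the construction interact only weakly.

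To pass from Weyl numbers to eigenvalues, we use the following.

\begin{proposition}\label{prop:stable}
Suppose $T$ is a Riesz operator on a complex Banach space, $x_n(T) = O(n^{-1/3})$, and the eigenvalues of $T$ are real, with $\lambda_n(T) \geq c n^{-1/3}$ for some $c>0$ and all $n$. If $K$ is compact and $x_n(K) = o(n^{-1/3})$, then $\sum_n |\lambda_n(T+K)|^3 = \infty$.
\end{proposition}

The proof adapts the subharmonicity method of Kalton \cite{Kal}. The operator to which we apply it is a dyadic fractional integral on the Lorentz space $L_{3,1}$. It is modelled on the fact that the eigenvalues of $(q,2)$-summing operators, $q>2$, lie in $\ell_{q,\infty}$ but not always in $\ell_q$ \cite{KRT}.

By Theorem~\ref{thm:decay} and Dvoretzky's theorem, our space fails the bounded compact approximation property. It is also non-reflexive. We leave open whether a counterexample can have a basis, or be reflexive.

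All proofs are in Section~\ref{proofs}. Scalars are real until the proof of Proposition~\ref{prop:stable}. Finite sets carry the uniform probability measure. We write $A \lesssim B$ if $A \leq CB$, where $C$ is an absolute constant unless stated otherwise.

\section{Proofs}\label{proofs}

For a finite rank operator $u$ from a Hilbert space to a Banach space $Y$, set
$$
\ell(u) = \E \Big\| \sum_i g_i u e_i \Big\| ,
$$
where $(e_i)$ is an orthonormal basis of $(\ker u)^\perp$ and the $g_i$ are independent standard Gaussians. This is a norm, and
$$
\|u\| \leq 2 \ell(u), \qquad \ell(u) \leq (\rank u)^{1/2} \|u\|, \qquad \ell(SuR) \leq \|S\| \, \ell(u) \, \|R\| .
$$
By Kahane's inequality, the second moment of $\|\sum_i g_i u e_i\|$ is $\lesssim \ell(u)^2$.

Let $\phi$ be a square integrable function on a probability space $(\Omega,\mu)$, with values in a finite dimensional subspace of $Y$. We identify $\phi$ with the operator $L_2(\mu) \to Y$, $f \mapsto \E (f\phi)$. Put $\|\phi\|_p = (\E \|\phi(\omega)\|^p)^{1/p}$. The operator norm of $\phi$ is at most $\|\phi\|_2$. For a subspace $H \subset L_2(\mu)$, we write $\phi \in H \otimes Y$ if all scalar components of $\phi$ belong to $H$. If $Y = L_1(\Omega')$, then Fubini's theorem and Minkowski's inequality give
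\begin{equation}
\sqrt{\pi/2} \; \ell(\phi) = \E_{\omega'} \|\phi(\cdot,\omega')\|_{L_2(\mu)} \geq \|\phi\|_2 \geq \|\phi\|_1 .
\label{eq:L1}
\end{equation}

On a finite dimensional Gaussian space, $R_k$ denotes the projection onto the $k$-th Wiener chaos, and $O_\rho = \sum_k \rho^k R_k$ ($0<\rho<1$) is the Ornstein--Uhlenbeck operator. The latter is a contraction on vector valued $L_p$, $p \geq 1$.

We first select the building blocks. Given $\delta>0$ and a finite set $\Omega$, call a subspace $H \subset L_2(\Omega)$ {\it $M$-spread} if $2^M$ divides $|\Omega|$ and the following holds for $1 \leq m \leq M$. Whenever $f_1, \ldots, f_m \in H$ are orthonormal, $\Omega$ is partitioned into $2^m$ cells of equal size, and $h_1, \ldots, h_m$ are constant on each cell,
\begin{equation}
\sum_{i=1}^m \|f_i - h_i\|_1 \geq \delta m .
\label{eq:spread}
\end{equation}

\begin{lemma}\label{l:random}
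There is an absolute constant $\delta \in (0,1)$ with the following property. For all $M, n \geq 1$, there exist a finite set $\Omega$ and subspaces $B \subset W \subset L_2(\Omega)$ such that $\dim W/B = n$, and both $W$ and $B^\perp$ are $M$-spread.
\end{lemma}

\begin{proof}
Let $N = |\Omega|$ be a large power of $2$. Fix $m \leq M$, and let $\mathcal S$ be the set of all orthonormal $m$-tuples in $L_2(\Omega)$ which violate \eqref{eq:spread} for some partition and some $(h_i)$.

We construct a net in $\mathcal S$. There are at most $2^{mN}$ partitions. A violating tuple $(h_i)$ has $\|h_i\|_\infty \leq 2^m \|h_i\|_1 \leq 2^m(1+m)$. Round its $m2^m$ values to multiples of $\delta$, obtaining $(h_i')$. For a given partition, the number of possible outcomes is bounded by a constant $A = A(m,\delta)$, and $\sum_i \|f_i - h_i'\|_1 \leq 2\delta m$. Now round the $mN$ values of $(f_i - h_i')/\delta$ towards zero. The result is an integer vector of $\ell_1$ norm at most $2mN$, and there are at most $2^{mN} \binom{3mN}{mN} \leq 16^{mN}$ such vectors. Thus $\mathcal S$ is covered by $A \cdot 32^{mN}$ balls of radius $\delta$ in the uniform norm. Hence it contains a $2\delta$-net of at most that cardinality.

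Let $\Gamma : L_2(\Omega) \to \ell_2^{N/4}$ be a standard Gaussian operator. With probability tending to $1$, we have $\|\Gamma\| \leq 2\sqrt N$. Suppose this holds, and $\ker \Gamma$ contains a tuple from $\mathcal S$. Then some tuple $(f_i')$ of the net satisfies
$$
\sum_{i=1}^m \|\Gamma f_i'\|^2 \leq 16 \delta^2 m N .
$$
For a fixed orthonormal tuple, the left side is the squared length of a standard Gaussian vector of dimension $mN/4$. So the inequality has probability at most $(64 e \delta^2)^{mN/8}$. Fix $\delta$ with $32 (64 e\delta^2)^{1/8} < 1$. By the union bound, $\ker \Gamma$ is $M$-spread with probability tending to $1$ as $N \to \infty$.

The property passes to subspaces. Therefore it holds, with probability tending to $1$, for a uniformly distributed subspace of any dimension at most $3N/4$. It remains to take a uniformly distributed pair $B \subset W$ of dimensions $N/2$ and $N/2+n$.
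\end{proof}

From now on, $\delta$ is fixed. We say that a finite dimensional space $Y$ has {\it property $(D)$}, where $D \geq 1$, if $\|\psi\|_1 \leq D \ell(\psi)$ for every square integrable $Y$-valued function $\psi$ on any probability space. This is a form of cotype $2$.

\begin{lemma}\label{l:kashin}
Suppose $H \subset L_2(\Omega)$ is $M$-spread, $\dim Y \leq M$, and $Y$ has property $(D)$. Then $\ell(\phi) \leq 16 D \delta^{-2} \|\phi\|_1$ for every $\phi \in H \otimes Y$.
\end{lemma}

\begin{proof}
Write $\phi = \sum_{i=1}^m f_i \otimes z_i$, where $m \leq M$ and the $f_i \in H$ are orthonormal. For an $m \times m$ matrix $S = (s_{ik})$, let $p(S) = \E \|\sum_{i,k} s_{ik} g_k z_i\|$. This is a seminorm, $p(I) = \ell(\phi)$, and $p(SU) = p(S)$ for orthogonal $U$. By the Hahn--Banach theorem, there is a matrix $A$ with $\tr A = p(I)$ and $\tr (A^t S) \leq p(S)$ for all $S$. Taking $S$ orthogonal, we see that the trace norm of $A$ equals its trace. Hence $A$ is symmetric and positive semidefinite. After an orthogonal change of the $f_i$ and the $z_i$, we may assume that $A$ is diagonal, with entries $\alpha_1 \geq \ldots \geq \alpha_m \geq 0$.

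We define signs $\sigma_1, \ldots, \sigma_m : \Omega \to \{\pm 1\}$ by a discrete version of the Knothe rearrangement. Suppose $\sigma_1, \ldots, \sigma_{i-1}$ divide $\Omega$ into $2^{i-1}$ cells of equal size. Split each cell into two halves of equal size according to the values of $f_i$, and let $\sigma_i = 1$ on the upper half and $\sigma_i=-1$ on the lower one. Let $h_i$ be equal, on each cell, to a number separating the values of $f_i$ on the two halves. Then $\E (h_i \sigma_i) = 0$, so $\E (f_i \sigma_i) = \|f_i - h_i\|_1$.

By \eqref{eq:spread}, $\sum_{i \leq k} \E (f_i\sigma_i) \geq \delta k$ for each $k \leq m$. Take $s_{ik} = \E (f_i \sigma_k)$. Summation by parts yields
\begin{equation}
\E \Big\| \sum_k g_k \, \E(\sigma_k \phi) \Big\| = p(S) \geq \sum_i \alpha_i \E (f_i \sigma_i) \geq \delta \tr A = \delta \ell(\phi) .
\label{eq:chaos}
\end{equation}

For $g \in \R^m$, let $\Phi(g)$ be the average of $\phi$ over the cell where $\sigma_k = \operatorname{sign} g_k$ for all $k$. Regard $\Phi$ as a function on Gaussian space. Then $\|\Phi\|_1 \leq \|\phi\|_1$. As an operator, $\Phi$ is the composition of $\phi$ with a contraction, so $\ell(\Phi) \leq \ell(\phi)$. Moreover, $R_1 \Phi = \sqrt{2/\pi} \sum_k g_k \E(\sigma_k\phi)$. Write
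$$
R_1 \Phi = \rho^{-1} (O_\rho \Phi - \E \Phi) - \Psi, \qquad \Psi = \sum_{k \geq 2} \rho^{k-1} R_k \Phi .
$$
The multiplier defining $\Psi$ has norm at most $\rho$ on scalar $L_2$, hence $\ell(\Psi) \leq \rho \ell(\phi)$. By \eqref{eq:chaos} and property $(D)$,
$$
\sqrt{2/\pi} \; \delta \ell(\phi) \leq \|R_1\Phi\|_1 \leq 2 \rho^{-1} \|\phi\|_1 + D \rho \, \ell(\phi) .
$$
The choice $\rho = \delta/(2D)$ completes the proof.
\end{proof}

For $Y = \R$, we recover Kashin's inequality. There is an absolute constant $\kappa \geq 1$ such that every $M$-spread subspace $H$ satisfies
\begin{equation}
\|f\|_2 \leq \kappa \|f\|_1 \qquad (f \in H) .
\label{eq:scalar}
\end{equation}
The next lemma is essentially due to Kislyakov and Pisier (see \cite{Ki, PiG}). We include a short proof.

\begin{lemma}\label{l:lift}
Suppose $H \subset L_2(\Omega)$ satisfies \eqref{eq:scalar}. Then every operator $u$ from a Hilbert space to $L_1(\Omega)/H$ has a lifting $b$, with values in $L_1(\Omega)$, such that $\ell(b) \lesssim \ell(u)$. Consequently, $L_1(\Omega)/H$ has property $(D)$ with an absolute constant $D$.
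\end{lemma}

\begin{proof}
We may assume that the domain of $u$ is $\ell_2^m$. Let $g$ be a standard Gaussian vector in it. Choose a measurable lifting $h(g) \in L_1(\Omega)$ of $ug$, with $\|h(g)\|_1 \leq 2\|ug\|$. Then $\|h\|_2 \lesssim \ell(u)$. The linear function $b = R_1 h$ lifts $u$, so $w = h - b$ takes its values in $H$.

We have $(O_{1/2} - \frac12) w = (O_{1/2} - \frac12) h$. This function is $H$-valued, and its norm in $L_2(L_1(\Omega))$ is at most $\frac32 \|h\|_2$. By \eqref{eq:scalar}, its norm in $L_2(L_2(\Omega))$ is at most $\frac32 \kappa \|h\|_2$. Since $R_1 w = 0$ and $|2^{-k} - \frac12| \geq \frac14$ for $k \neq 1$, the norm of $w$ in $L_2(L_2(\Omega))$ is at most $6\kappa \|h\|_2$. Therefore $\ell(b) \leq (1+6\kappa) \|h\|_2 \lesssim \ell(u)$.

For the last statement, lift a given function $\psi$ in this way, and apply \eqref{eq:L1} to the lifting.
\end{proof}

Fix a sequence $(n_j)_{j \geq 1}$ in which every positive integer occurs infinitely often. Using Lemma~\ref{l:random}, select recursively $B_j \subset W_j \subset L_2(\Omega_j)$ such that $\dim W_j/B_j = n_j$, and $W_j$ and $B_j^\perp$ are $M_j$-spread, where
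$$
M_j = \max\{1, |\Omega_1|, \ldots, |\Omega_{j-1}|\} .
$$
Let $P_j$ be the orthogonal projection onto $B_j$, and put $Z_j = L_1(\Omega_j)/W_j$. Applying \eqref{eq:scalar} to $f - P_j f \in B_j^\perp$, we get
\begin{equation}
\|f\|_2 \leq \kappa \|f\|_1 + (1+\kappa) \|P_j f\|_2 \qquad (f \in L_2(\Omega_j)) .
\label{eq:robust}
\end{equation}
For a function $\phi$ from $\Omega_j$ to a Banach space, set
$$
\Lambda_j(\phi) = \|\phi\|_1 + \ell(\phi P_j) .
$$

The following lemma expresses the weak interaction between different blocks. It can be viewed as a real analogue of the product expansion of pairs of random codes \cite{KP}.

\begin{lemma}\label{l:cross}
There is an absolute constant $C_0 \geq 1$ such that, if $i \neq j$, every $\phi : \Omega_j \to Z_i$ has a lifting $b : \Omega_j \to L_1(\Omega_i)$ with $\ell(b) \leq C_0 \Lambda_j(\phi)$.
\end{lemma}

\begin{proof}
Assume $\Lambda_j(\phi) = 1$. Suppose first that $i<j$. By Lemma~\ref{l:lift}, $Z_i$ has property $(D)$, so $\|\phi P_j\|_1 \lesssim 1$. The function $\phi - \phi P_j$ belongs to $B_j^\perp \otimes Z_i$, and $\dim Z_i \leq M_j$. By Lemma~\ref{l:kashin},
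$$
\ell(\phi - \phi P_j) \lesssim \|\phi - \phi P_j\|_1 \lesssim 1 .
$$
Thus $\ell(\phi) \lesssim 1$, and Lemma~\ref{l:lift} provides the lifting.

If $i>j$, we exchange the roles of the two variables. View $L_1(\Omega_i)$-valued functions on $\Omega_j$ as scalar functions on $\Omega_j \times \Omega_i$, with $P_j$ acting in the first variable. Choose a lifting $b_0$ of $\phi$ with $\|b_0\|_1 \leq 1$. By Lemma~\ref{l:lift}, $\phi P_j$ has a lifting $e$ with $\ell(e) \lesssim 1$, and we may assume that $e = P_j e$. By \eqref{eq:L1}, $\|e\|_1 \lesssim 1$. The function $w = P_j(b_0 - e)$ lifts zero, that is, $w(\omega,\cdot) \in W_i$ for each $\omega \in \Omega_j$.

Let $Y = L_1(\Omega_j)/B_j^\perp$. For $\omega' \in \Omega_i$, let $\psi(\omega') \in Y$ be the common class of $w(\cdot,\omega')$ and $(b_0-e)(\cdot,\omega')$. The first representative shows that $\psi \in W_i \otimes Y$, and the second that $\|\psi\|_1 \lesssim 1$. The space $Y$ has property $(D)$, and $\dim Y \leq M_i$. By Lemma~\ref{l:kashin}, $\ell(\psi) \lesssim 1$.

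By Lemma~\ref{l:lift}, $\psi$ has a lifting $\beta : \Omega_i \to L_1(\Omega_j)$ with $\ell(\beta) \lesssim 1$. Composing it with the orthogonal projection onto $W_i$, we may assume that $\beta(\omega,\cdot) \in W_i$ for each $\omega$. By \eqref{eq:L1}, $\|\beta\|_1 \lesssim 1$. Since $\beta$ lifts $\psi$, we have $P_j \beta = w$.

Now $b = b_0 - \beta$ lifts $\phi$, $\|b\|_1 \lesssim 1$, and $P_j b = e$. Apply \eqref{eq:robust} to $b(\cdot,\omega')$, and average over $\omega'$. By \eqref{eq:L1}, this gives $\ell(b) \lesssim \|b\|_1 + \ell(e) \lesssim 1$.
\end{proof}

We can now describe the space of Theorem~\ref{thm:decay}. Let $\E_m$ be the conditional expectation with respect to the dyadic intervals of length $2^{-m}$, and let $G_m$ be its range. On $E$, the operators $\E_m$ are contractions converging pointwise to the identity \cite[Chapter 2]{LT2}. Put $\theta = 1/(12 \kappa C_0)$, $X_0 = E$, and $N_0 = G_0$.

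Suppose a space $X_{j-1} \supset E$ and its finite dimensional subspace $N_{j-1}$ have been defined. Take a contraction $v_j : (W_j, \|\cdot\|_2) \to N_{j-1}$ which vanishes on $B_j$. We also regard it as an operator on $W_j \ominus B_j = \ell_2^{n_j}$. Set
$$
X_j = \big( X_{j-1} \oplus_1 L_1(\Omega_j) \big) \big/ \{ (\theta v_j w, -w) : w \in W_j \} .
$$
Since $\theta\kappa \leq 1$, \eqref{eq:scalar} shows that $X_{j-1}$ embeds into $X_j$ isometrically. The natural map $y_j : L_1(\Omega_j) \to X_j$ is a contraction, and
\begin{equation}
y_j w = \theta v_j w, \qquad \|y_j w\| \leq \theta \kappa \|w\|_1 \qquad (w \in W_j) .
\label{eq:relation}
\end{equation}
The quotient $X_j/X_{j-1}$ is isometric to $Z_j$. Denote the quotient map by $Q_j : X_j \to Z_j$, and let
$$
N_j = N_{j-1} + G_j + y_j(L_1(\Omega_j)) .
$$
Finally, let $X$ be the completion of $\bigcup_j X_j$. Then $\bigcup_j N_j$ is dense in $X$.

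We choose the operators $v_j$ as follows. As soon as $N_l$ is defined, select for each $n$ a countable dense set of contractions from $\ell_2^n$ to $N_l$. Arrange for each of them to be used at infinitely many later steps $j$ with $n_j = n$. Then every contraction $\ell_2^n \to X$ is the limit of a subsequence of $(v_j)$ along which $n_j=n$.

For a closed subspace $N \subset X$ and $\phi : \Omega_j \to X$, write $\Lambda_j^N(\phi)$ for the value of $\Lambda_j$ at the image of $\phi$ in $X/N$.

\begin{lemma}\label{l:peel}
Suppose $i \neq j$, $N \subset X_{i-1}$ is a closed subspace, and $\phi : \Omega_j \to X_i$. Then there exists $b : \Omega_j \to L_1(\Omega_i)$ such that $\phi - y_i b$ takes its values in $X_{i-1}$, and
$$
\Lambda_j^N(\phi - y_i b) + \frac{\ell(b)}{4C_0} \leq \Lambda_j^N(\phi) .
$$
\end{lemma}

\begin{proof}
We claim that, if $x \in X_i$, $f \in L_1(\Omega_i)$, and $x - y_i f \in X_{i-1}$, then
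\begin{equation}
\dist(x - y_i f, N) + \tfrac12 \|Q_i x\| \leq \dist(x,N) + \theta\kappa \|f\|_1 .
\label{eq:point}
\end{equation}
Since $x$ can be translated by elements of $N$, it suffices to consider $N = \{0\}$. Take any representation $x = x_0 + y_i f_0$ with $x_0 \in X_{i-1}$. Then $f_0 - f \in W_i$, and $\|Q_i x\| \leq \|f_0\|_1$. By \eqref{eq:relation},
$$
\|x - y_i f\| \leq \|x_0\| + \theta\kappa ( \|f_0\|_1 + \|f\|_1 ) \leq \|x_0\| + \|f_0\|_1 - \tfrac12 \|Q_i x\| + \theta\kappa \|f\|_1 .
$$
Taking the infimum over the representations proves the claim.

Let $\tau = \Lambda_j(Q_i \phi)$. By Lemma~\ref{l:cross}, $Q_i\phi$ has a lifting $b$ with $\ell(b) \leq C_0 \tau$. By \eqref{eq:L1}, $\Lambda_j(b) \leq 3 C_0 \tau$. Apply \eqref{eq:point} to the values of the functions $\phi$ and $b$ at a point of $\Omega_j$. Apply it also to the values of the operators $\phi$ and $b$ at a standard Gaussian vector in $B_j$. Averaging and adding, we obtain
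$$
\Lambda_j^N(\phi - y_i b) + \frac{\tau}{2} \leq \Lambda_j^N(\phi) + 3 \theta\kappa C_0 \tau = \Lambda_j^N(\phi) + \frac{\tau}{4} .
$$
As $\tau \geq \ell(b)/C_0$, the lemma follows.
\end{proof}

We need two standard facts. First, if $Y$ has cotype $q$ and $u$ is an operator from a Hilbert space to $Y$, then
\begin{equation}
k^{1/q} a_k(u) \leq C_Y \sup \{ \ell(u|_H) : \dim H \leq k \} ,
\label{eq:cotype}
\end{equation}
where $C_Y$ depends only on the cotype constant. Indeed, if $a_k(u)>0$, choose recursively orthonormal vectors $e_1, \ldots, e_k$ with $\|ue_i\| \geq a_i(u)/2$, and apply the cotype inequality to them. Second, a Banach lattice $E$ of finite cotype satisfies Maurey's inequality \cite[Sections 1.d and 1.f]{LT2}: for $u : \ell_2^n \to E$,
\begin{equation}
\ell(u) \ \text{is equivalent to} \ \Big\| \Big( \sum_{i=1}^n |u e_i|^2 \Big)^{1/2} \Big\|_E ,
\label{eq:maurey}
\end{equation}
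with constants depending only on $E$.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
In this proof, the implied constants may depend on $E$. Let $K \in B(X)$ be compact. Suppose $m \geq 0$ and $\vr>0$ satisfy $\dist(Kx,N_m) \leq \vr$ whenever $\|x\| \leq 1$. We shall show that
\begin{equation}
x_{k + \dim N_m}(K) \lesssim \vr k^{-1/q} \qquad (k \geq 1) .
\label{eq:goal}
\end{equation}
Both assertions follow from this. For the first, take $m=0$ and $\vr = \|K\|$. For the second, note that by compactness every $\vr>0$ is admissible for some $m$.

We begin by defining an operator $R : X_m \to E$. On $E$, let $R = I - \E_m$. Extend it successively to $X_1, \ldots, X_m$ by setting $R y_i = 0$. This is consistent with \eqref{eq:relation}, because $v_i$ takes its values in $N_{i-1}$, where $R$ already vanishes. The norm remains at most $2$. Since $R$ vanishes on $N_m$, we have
\begin{equation}
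x - Rx \in N_m, \qquad \|Rx\| \leq 2 \dist(x,N_m) \qquad (x \in X_m) .
\label{eq:R}
\end{equation}

By compactness, there are positive numbers $\eta_j \to 0$ such that $\dist(Kx, X_{j-1}) \leq \eta_j$ whenever $\|x\| \leq 1$. Fix $j>m$, and write $\eta = \eta_j$ and $n = n_j$. Let $\phi : \Omega_j \to X$ be the function representing the operator $Ky_j$, that is, $\phi(\omega) = K y_j (|\Omega_j| \mathbf 1_{\{\omega\}})$. Then
$$
\dist(\phi(\omega), N_m) \leq \vr, \qquad \dist(\phi(\omega), X_{j-1}) \leq \eta .
$$
By \eqref{eq:relation}, $\phi P_j = 0$ and $\phi|_{W_j} = \theta K v_j$. We decompose $\phi$ in three stages.

First consider the blocks with index greater than $j$. Since $\Omega_j$ is finite, there exist $l>j$ and $\phi' : \Omega_j \to X_l$ with $\|\phi - \phi'\|_2 \leq \eta$ and $\ell(\phi-\phi') \leq \eta$. Then $\Lambda_j^{X_{j-1}}(\phi') \leq 3\eta$. Apply Lemma~\ref{l:peel}, with $N = X_{j-1}$, for $i = l, l-1, \ldots, j+1$. We obtain functions $b_i$ such that $\sum_{i>j} \ell(b_i) \lesssim \eta$ and $\chi = \phi' - \sum_{i>j} y_i b_i$ takes its values in $X_j$. By \eqref{eq:L1}, the difference $\xi = \phi - \chi$ satisfies
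$$
\|\xi\|_2 + \ell(\xi) \lesssim \eta .
$$

Next consider the block $j$ itself, to which Lemma~\ref{l:peel} does not apply. Here we use the fact that $v_j$ has rank at most $n$. We have $\|Q_j \chi\|_2 \leq \eta + \|\xi\|_2 \lesssim \eta$. Lifting pointwise, find $b : \Omega_j \to L_1(\Omega_j)$ such that $\|b\|_2 \lesssim \eta$ and
$$
\psi = \chi - y_j b = \phi - \xi - y_j b
$$
takes its values in $X_{j-1}$. As $\chi P_j = -\xi P_j$, Lemma~\ref{l:lift} gives a lifting $e$ of $Q_j \chi P_j$ with $\ell(e) \lesssim \eta$.

The operator $w = bP_j - e$ takes its values in $W_j$. Its norm is $\lesssim \eta$ as a map into $L_1(\Omega_j)$, and hence, by \eqref{eq:scalar}, as a map into $L_2(\Omega_j)$. Thus $y_j w = \theta v_j w$ has rank at most $n$ and norm $\lesssim \eta$, so $\ell(y_j w) \lesssim \sqrt n \, \eta$. Since $\psi P_j = -\xi P_j - y_j e - y_j w$, we get $\ell(\psi P_j) \lesssim \sqrt n \, \eta$. Also,
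$$
\E \dist(\psi(\omega),N_m) \leq \vr + \|\xi\|_1 + \|b\|_1 .
$$
Therefore $\Lambda_j^{N_m}(\psi) \lesssim \vr + \sqrt n \, \eta$.

Finally, apply Lemma~\ref{l:peel} to $\psi$, with $N = N_m$, for $i = j-1, \ldots, m+1$. We obtain $\psi = \psi' + \sum_{m<i<j} y_i b_i$, where $\psi'$ takes its values in $X_m$, and
$$
\Lambda_j^{N_m}(\psi') + \sum_{m<i<j} \ell(b_i) \lesssim \vr + \sqrt n \, \eta .
$$
Let $\zeta = R\psi'$, which is an $E$-valued function. Apply \eqref{eq:robust} to $\zeta(\cdot,t)$ for almost every $t \in [0,1]$, and take norms in $E$. By \eqref{eq:maurey} and \eqref{eq:R},
$$
\ell(\zeta) \lesssim \big\| \E_\omega |\zeta(\omega)| \big\|_E + \ell(\zeta P_j) \leq \Lambda_j(\zeta) \leq 2 \Lambda_j^{N_m}(\psi') \lesssim \vr + \sqrt n \, \eta .
$$

Altogether,
$$
\phi = (\xi + y_j b) + (\psi' - R\psi') + \Big( \zeta + \sum_{m<i<j} y_i b_i \Big) .
$$
The first term has operator norm $\lesssim \eta$. The second takes its values in $N_m$. The third is the composition of a contraction with the operator $(\zeta, (b_i))$ into $E \oplus_1 \big( \bigoplus_i L_1(\Omega_i) \big)_1$. This space has cotype $q$, with a constant depending only on $E$. Restricting to $W_j \ominus B_j$ and using \eqref{eq:cotype}, we conclude that
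$$
a_{k + \dim N_m}(K v_j) \lesssim k^{-1/q} (\vr + \sqrt{n_j} \, \eta_j) + \eta_j .
$$

Given a contraction $v : \ell_2^n \to X$, let $j \to \infty$ along a subsequence with $n_j = n$ and $v_j \to v$. Then $a_{k+\dim N_m}(Kv) \lesssim \vr k^{-1/q}$. For a contraction $u : \ell_2 \to X$, the compact operator $Ku$ is the norm limit of its compositions with the coordinate projections onto $\ell_2^n$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Consider the Riesz operators $T + sK$, $s \in \mathbb C$, and write $\lambda_n(s)$ for their eigenvalues. Fix $L>2$. The constants $c_1, C_1, C_2, \ldots$ below do not depend on $L$.

By additivity, $x_n(T+sK) \leq C_1 n^{-1/3}$ for $|s| \leq L$, once $n$ is large enough in terms of $L$. By \eqref{eq:weyl}, there is $n_0 = n_0(L)$ such that
\begin{equation}
|\lambda_n(s)| \leq C_2 n^{-1/3} \qquad (n \geq n_0, \ |s| \leq L) .
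\label{eq:eig}
\end{equation}
The first $n_0$ eigenvalues are bounded by $\|T\| + L\|K\|$.

Let $\chi : [0,\infty) \to [0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $h(z) = \chi(|z|) \operatorname{Re} z^3$. Its Laplacian is bounded, and vanishes outside the annulus $\mathcal A = \{1 \leq |z| \leq 2\}$. The Laplacian of
$$
g(z) = C_3 \int_{\mathcal A} \log_+ (|z|/|\zeta|) \, d\mathrm{Area}(\zeta)
$$
equals $2\pi C_3 \mathbf 1_{\mathcal A}$. Hence, for $C_3$ large, $g+h$ and $g-h$ are continuous subharmonic functions which vanish on the unit disc. Moreover, $0 \leq g(z) \leq C_4 \log_+ |z|$. For $r>0$, define the finite sums
$$
U_r(s) = \sum_n h(\lambda_n(s)/r), \qquad V_r(s) = \sum_n g(\lambda_n(s)/r) .
$$

The functions $V_r \pm U_r$ are continuous and subharmonic in $s$. To see this near a point $s_0$, choose $t \in (0,r)$ such that the circle $|\lambda| = t$ misses the spectrum of $T + s_0K$. The Riesz projection for $\{|\lambda|>t\}$ is holomorphic near $s_0$, and has constant finite rank. So the eigenvalues outside the circle are the roots of a monic polynomial whose coefficients are holomorphic in $s$. Off a discrete set, these roots are locally holomorphic, and our sums are subharmonic there. The discrete set is removable by continuity.

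By \eqref{eq:eig}, for $|s| \leq L$ and all sufficiently small $r$,
$$
0 \leq V_r(s) \leq C_5 r^{-3}, \qquad
|U_r(s)| \leq r^{-3} \sum_{|\lambda_n(s)|>r} |\lambda_n(s)|^3 \leq C_6 r^{-3} \log(1/r) .
$$
The hypothesis on the eigenvalues of $T$ gives $U_r(0) \geq c_1 r^{-3} \log(1/r)$ for small $r$, with $c_1>0$.

Let $\mu_0$ and $\mu_1$ be the harmonic measures of the disc $|s|<L$ at the points $0$ and $1$. The density of $\mu_1$ with respect to $\mu_0$ differs from $1$ by at most $2/(L-1)$. By subharmonicity, and since $V_r \geq 0$,
$$
U_r(0) \leq \int (V_r + U_r) \, d\mu_0, \qquad - U_r(1) \leq \int (V_r - U_r) \, d\mu_1 .
$$
Adding these inequalities yields
$$
U_r(1) \geq \Big( c_1 - \frac{2C_6}{L-1} \Big) r^{-3} \log(1/r) - 2C_5 r^{-3} .
$$
Fix $L$ so large that the coefficient in parentheses is positive. Then $r^3 U_r(1) \to \infty$ as $r \to 0$. As $r^3 U_r(1) \leq \sum_n |\lambda_n(T+K)|^3$, the series diverges.
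\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:west}]
Let $E = L_{3,1}[0,1]$, with the norm $\|f\| = \int_0^1 t^{-2/3} f^*(t) \, dt$, where $f^*$ is the decreasing rearrangement of $|f|$. This is a separable rearrangement invariant space of cotype $3$ \cite{Cr}. Let $X \supset E$ be the space given by Theorem~\ref{thm:decay}.

Define $Af = \sum_{k=0}^\infty 2^{-k/3} \E_k f$. Since
$$
\sum_k 2^{-k/3} \|\E_k f\|_\infty \leq \sum_k 2^{2k/3} \int_0^{2^{-k}} f^*(t) \, dt \leq 3 \|f\| ,
$$
$A$ maps $E$ boundedly into $L_\infty[0,1]$. By the injectivity of $L_\infty$, it extends to an operator $\tilde A : X \to L_\infty$ of the same norm. Let $J : L_\infty \to E \subset X$ be the inclusion, and set $T = J \tilde A$. The series for $AJ$ converges in $B(L_\infty)$, so $T^2 = J (AJ) \tilde A$ is approximable.

Next we estimate the Weyl numbers of $T$. If $u : \ell_2 \to X$ is a contraction and $e_1, \ldots, e_k$ are orthonormal, then $\sum_i |\tilde A u e_i|^2 \leq \|\tilde A\|^2$ almost everywhere. By \eqref{eq:maurey} and \eqref{eq:cotype}, $x_k(T) = O(k^{-1/3})$.

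Now pass to the complexification $X_{\mathbb C} = X \oplus X$, and keep the notation $T$ for the complexified operator. A compact operator $K$ on $X_{\mathbb C}$ is a $2 \times 2$ matrix of compact operators on $X$. By Theorem~\ref{thm:decay} and additivity, its real Weyl numbers are $o(n^{-1/3})$. Similarly, those of $T$ are $O(n^{-1/3})$.

The complex Weyl numbers do not exceed the real ones. Indeed, for an operator $u$ defined on a Hilbert space, $a_n(u)$ is the infimum of $\|u|_H\|$ over the closed subspaces $H$ of codimension less than $n$. If $H$ has real codimension less than $n$, then $H \cap iH$ has complex codimension less than $n$.

It remains to find the eigenvalues of $T$. A generalized eigenvector for a non-zero eigenvalue lies in the range of $T$, hence in $L_\infty$, where $T$ acts as $A$. Put $D_0 = \E_0$ and $D_k = \E_k - \E_{k-1}$ for $k \geq 1$. Then
$$
D_k A = A D_k = c \, 2^{-k/3} D_k, \qquad c = (1 - 2^{-1/3})^{-1} ,
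$$
and the $D_k$ separate the points of $L_\infty$. So the non-zero eigenvalues of $T$ are the numbers $c \, 2^{-k/3}$, with multiplicity $1$ for $k=0$ and $2^{k-1}$ for $k \geq 1$. In particular, $\lambda_n(T) \geq c (2n)^{-1/3}$ for all $n$.

By Proposition~\ref{prop:stable}, $\sum_n |\lambda_n(T+K)|^3 = \infty$ for every compact operator $K$ on $X_{\mathbb C}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMSW} B.~A.~Barnes, G.~J.~Murphy, M.~R.~F.~Smyth, and T.~T.~West, {\it Riesz and Fredholm theory in Banach algebras}, Pitman, Boston, 1982.

\bibitem{Cr} J.~Creekmore, Type and cotype in Lorentz $L_{pq}$ spaces, {\it Indag. Math.} 43 (1981), 145--152.

\bibitem{DH} K.~R.~Davidson and D.~A.~Herrero, Decomposition of Banach space operators, {\it Indiana Univ. Math. J.} 35 (1986), 333--343.

\bibitem{Jo} K.~John, On the compact non-nuclear operator problem, {\it Math. Ann.} 287 (1990), 509--514.

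\bibitem{KRe} R.~J.~Kaiser and J.~R.~Retherford, Preassigning eigenvalues and zeros of nuclear operators, {\it Studia Math.} 81 (1985), 127--133.

\bibitem{KP} G.~Kalachev and P.~Panteleev, Two-sided robustly testable codes, preprint, 2022.

\bibitem{Kal} N.~J.~Kalton, Spectral characterization of sums of commutators I, {\it J. Reine Angew. Math.} 504 (1998), 115--125.

\bibitem{Ka} B.~S.~Kashin, Diameters of some finite-dimensional sets and classes of smooth functions, {\it Izv. Akad. Nauk SSSR Ser. Mat.} 41 (1977), 334--351.

\bibitem{Ki} S.~V.~Kislyakov, On spaces with ``small'' annihilators, {\it Zap. Nauchn. Sem. LOMI} 65 (1976), 192--195.

\bibitem{KRT} H.~K\"onig, J.~R.~Retherford, and N.~Tomczak-Jaegermann, On the eigenvalues of $(p,2)$-summing operators and constants associated with normed spaces, {\it J. Funct. Anal.} 37 (1980), 88--126.

\bibitem{LR} C.~Laurie and H.~Radjavi, On the West decomposition of Riesz operators, {\it Bull. London Math. Soc.} 12 (1980), 130--132.

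\bibitem{LT2} J.~Lindenstrauss and L.~Tzafriri, {\it Classical Banach spaces II}, Springer, Berlin, 1979.

\bibitem{Oi} T.~Oikhberg, Rate of decay of $s$-numbers, {\it J. Approx. Theory} 163 (2011), 311--327; arXiv:1009.4278.

\bibitem{Ol} C.~L.~Olsen, A structure theorem for polynomially compact operators, {\it Amer. J. Math.} 93 (1971), 686--698.

\bibitem{Pie} A.~Pietsch, {\it Eigenvalues and $s$-numbers}, Cambridge University Press, Cambridge, 1987.

\bibitem{PiG} G.~Pisier, Counterexamples to a conjecture of Grothendieck, {\it Acta Math.} 151 (1983), 181--208.

\bibitem{St} J.~G.~Stampfli, Compact perturbations, normal eigenvalues and a problem of Salinas, {\it J. London Math. Soc.} (2) 9 (1974), 165--175.

\bibitem{We} T.~T.~West, The decomposition of Riesz operators, {\it Proc. London Math. Soc.} (3) 16 (1966), 737--752.

\bibitem{Zh} H.~Zhong, On B-convex spaces and West decomposition of Riesz operators on them (Chinese), {\it Acta Math. Sinica} 37 (1994).

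\end{thebibliography}

\end{document}
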